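# Blocks with a central element in their fusion system: a $Z^*$-theorem for derived categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glauberman's $Z^*$-theorem suggests that a block of a finite group should resemble the corresponding block of the centraliser of any subgroup of the centre of its fusion system. We prove that, over an algebraically closed field of characteristic $p$, these two blocks are derived equivalent, for every prime and every defect group. In particular they have the same numbers of ordinary and modular irreducible characters. The proof does not use the classification of finite simple groups. One step resembles the method by which Holm, Kessar and Linckelmann [10] lift relations to a $2$-adic ring with the help of the centre.

## Introduction

Fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. Let $\mathcal O$ be the ring of Witt vectors of $k$, and $K$ an algebraic closure of its field of fractions. Let $b$ be a block of $\mathcal OG$, for a finite group $G$, with maximal Brauer pair $(P,e_P)$ and fusion system $\mathcal F$. The centre $Z(\mathcal F)$ consists of those $z\in Z(P)$ such that every morphism in $\mathcal F$ extends to one fixing $z$. If $R\le Z(\mathcal F)$ and $(R,e_R)\le(P,e_P)$, then the block $e_R$ of $C_G(R)$ again has defect group $P$ and fusion system $\mathcal F$.

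When $b$ is the principal block, the two block algebras are isomorphic. This follows from Glauberman's $Z^*$-theorem [8] and from its analogue for odd primes, whose proof needs the classification of finite simple groups [9]. For arbitrary blocks, comparing $b$ with $e_R$ is a problem which goes back to Broué. Kessar and Linckelmann [12] obtained a Morita equivalence over $k$ when $P$ is quaternion of order $8$; see [10] and [6] for later work on quaternion defect groups.

In general, $b$ is known to have at least as many ordinary and modular irreducible characters as $e_R$, with equality if $P$ is abelian (Watanabe [21]; Külshammer, Okuyama and Watanabe [14]). Equality for all $P$ is predicted by Alperin's weight conjecture. For abelian $P$, a derived equivalence follows from the known cases of Broué's abelian defect group conjecture, such as the recent ones with cyclic or Klein four hyperfocal subgroup (see [11] and its references). We need no hypothesis on $P$ or $\mathcal F$:

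**Theorem A.** *For every subgroup $R$ of $Z(\mathcal F)$, the algebras $kG\bar b$ and $kC_G(R)e_R$ are derived equivalent.*

**Corollary.** *The blocks $b$ and $e_R$ have the same number of ordinary irreducible characters and the same number of simple modules. The Brauer homomorphism induces an isomorphism $Z(kG\bar b)\cong Z(kC_G(R)e_R)$. All Cartan invariants of $b$ are divisible by $|Z(\mathcal F)|$.*

If $P$ is abelian, then $Z(\mathcal F)=C_P(N_G(P,e_P))$. Theorem A thus reduces Broué's conjecture over $k$ to the blocks for which this subgroup is central in $G$.

Theorem A follows by induction from a statement about one element, which also gives information over $\mathcal O$.

**Theorem B.** *Let $z\in Z(\mathcal F)$ with $z^p\in Z(G)$. Set $L=C_G(z)$ and $e=e_{\langle z\rangle}$.*

(i) *There is $u\in Z(\mathcal OGb)$ such that $u^p=z^pb$ and $\mathrm{Br}_{\langle z\rangle}(u)e=ze$.*

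(ii) *There is a tilting complex over $\mathcal OGb$ whose endomorphism algebra $\Lambda$ is $\mathcal O$-free and satisfies $k\otimes_{\mathcal O}\Lambda\cong kLe$.*

Central units as in (i) were studied by Robinson [18] for principal blocks, in connection with the odd $Z^*$-theorem. Both the unit and the complex come from explicit relations for the action of $z$ on a projective module. For an algebra $E$ and a unit $z$ with $z^p$ central, let $E^z$ be the centraliser of $z$, and put
$$\mathrm{Tr}(a)=\sum_{i=0}^{p-1}z^iaz^{-i},\qquad E(z)=E^z/\mathrm{Tr}(E).$$

**Theorem C.** *Let $A$ be an $\mathcal O$-algebra, free of finite rank, with $Z(A)$ local and $K\otimes_{\mathcal O}A$ semisimple. Let $X$ be a projective $A$-module, let $E=\mathrm{End}_A(X)$, and let $z\in E^\times$ satisfy $z^p=\gamma$ for some $\gamma\in Z(A)$. Suppose that*

(a) *conjugation by $z$ permutes an $\mathcal O$-basis of $E$;*

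(b) *the canonical map $Z(A)\to Z(E(z))$ is surjective;*

(c) *the trace of $z$ on $X\otimes_AS$ is nonzero for every simple left $K\otimes_{\mathcal O}A$-module $S$.*

*Then there are $u\in Z(A)$ and a bounded complex $(C,d)$ of projective $A$-modules with the following properties.*

(i) *We have $u^p=\gamma$, and $u$ and $z$ have the same image in $E(z)$.*

(ii) *We have $\mathrm{Hom}_{K^b(A)}(C,C[n])=0$ for $n\neq0$, and $\mathrm{End}_{K^b(A)}(C)$ is $\mathcal O$-free with reduction $E(z)$ modulo $p$.*

(iii) *Let $T^0$ and $T^1$ be the sums of the even and of the odd terms of $C$. There is a $z$-stable decomposition $X=X'\oplus X''$ such that the projection onto $X''$ lies in $\mathrm{Tr}(E)$, and $X'$ is the direct sum of $T^0$ and $p-1$ copies of $T^1$. Writing $m_i$ for the $i$-th copy of $m\in T^1$, the element $\xi=z-u$ acts on $X'$ by*
$$
\begin{aligned}
\xi(m)&=(dm)_1 &&(m\in T^0),\\
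\xi(m_i)&=m_{i+1} &&(m\in T^1,\ 1\le i\le p-2),\\
\xi(m_{p-1})&=dm-\sum_{i=1}^{p-1}\binom pi u^{p-i}m_i &&(m\in T^1).
\end{aligned}\tag{1}
$$

In [10], relations known modulo $2$ are lifted using the fact that the centre over $\mathcal O$ maps onto the centre over $k$. The errors are absorbed into central elements, which are then computed by evaluating irreducible characters. Our treatment of the relations (1), in 2.4 and 2.5, is similar. The same surjectivity is used once more, in 3.1, to remove the self-extensions of $C$.

Two ideas are borrowed. The module $X'$ comes from a tensor product of matrix factorisations, as in the work of Eisenbud [7] and Knörrer [13]. Treating the Brauer construction as Tate cohomology is the point of view of Smith theory; see for instance [20].

Section 1 verifies the hypotheses of Theorem C for blocks, Section 2 establishes the relations, and the three theorems are proved in Section 3.

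**Notation.** Modules are finitely generated right modules unless stated otherwise, and maps act on the left. A bar denotes reduction modulo $p$. If $\chi$ is an irreducible character of $K\otimes_{\mathcal O}A$, then $S_\chi$ is a left module affording it and $\omega_\chi$ is its central character. For blocks and source idempotents see [19], and for fusion systems see [1].

## 1 The centre and the characters of $\mathcal OGb$

Let $z$, $L$ and $e$ be as in Theorem B. Put $B=\mathcal OGb$ and $\mathrm{Br}=\mathrm{Br}_{\langle z\rangle}$, and let $\hat e$ be the block of $\mathcal OL$ lifting $e$. Since every morphism $\langle z\rangle\to P$ in $\mathcal F$ fixes $z$, we have:
$$\text{if } g\in G \text{ and } (\langle z\rangle,e)\le{}^g(P,e_P),\text{ then } g\in L.\tag{2}$$
The two results of this section are known (see [14] and [4]). We include short proofs.

**Proposition 1.1.** *The map $Z(B)\to Z(kLe)$ sending $a$ to $\mathrm{Br}(a)e$ is surjective.*

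*Proof.* Let $i\in B^P$ be a source idempotent with $\mathrm{Br}_P(i)e_P\ne0$, and let $I$ be the ideal of $B^P$ generated by $i$. For $y\in I$, Mackey's formula gives
$$\mathrm{Tr}_P^G(y)=\sum_{g\in[L\backslash G/P]}\mathrm{Tr}_{L\cap{}^gP}^L({}^gy).$$
The terms with $z\notin{}^gP$ are killed by $\mathrm{Br}$. If $z\in{}^gP$, then $\mathrm{Br}({}^gi)$ lies in the block $e'$ of $kL$ with $(\langle z\rangle,e')\le{}^g(P,e_P)$. By (2) we have $e'\ne e$ unless $g\in L$. Hence
$$\mathrm{Br}(\mathrm{Tr}_P^G(y))e=\mathrm{Tr}_P^L(\mathrm{Br}(y)).$$
Now $\mathrm{Br}(i)$ is a source idempotent of $e$, and $\mathrm{Br}(I)$ is the ideal of $(kLe)^P$ which it generates. So $\mathrm{Tr}_P^L(\mathrm{Br}(I))$ is an ideal of $Z(kLe)$ containing $e$. $\square$

**Proposition 1.2.** *We have $\chi(z\hat e)\neq0$ for every irreducible character $\chi$ of $b$.*

*Proof.* Put $y=\mathrm{Tr}_L^G(z\hat e)b$. Then $\mathrm{Br}_P(y)e_P$ is the sum of the elements ${}^gz\,\mathrm{Br}_P({}^g\hat e)e_P$ over the cosets $gL$ with $P\le{}^gL$.

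Suppose that the term for $g$ is nonzero. Then $P$ lies in a defect group of ${}^ge$, and is one by its order. Therefore ${}^gz\in P$ and ${}^g(\langle z\rangle,e)\le(P,e_P)$, so $g\in L$ by (2).

Thus $\mathrm{Br}_P(y)e_P=ze_P$, and $y$ is a unit of the local ring $Z(B)$. It follows that $|G:L|\,\chi(z\hat e)=\chi(1)\omega_\chi(y)\ne0$. $\square$

**Corollary 1.3.** *The hypotheses of Theorem C hold for $A=B$, $X=\hat eB$ and $\gamma=z^pb$, with $z$ acting by left multiplication. Here $E=\hat eB\hat e$, and the canonical map $kLe\to\bar E^z$ induces an isomorphism $kLe\cong E(z)$.*

*Proof.* Under conjugation by $z$, the lattice $E$ is a direct summand of $\mathcal OG$. This gives (a), and $\mathrm{Br}$ identifies $E(z)$ with $kLe$. Conditions (b) and (c) are 1.1 and 1.2. $\square$

## 2 The algebra $E$

In this section $A$, $X$, $E$, $z$ and $\gamma$ are as in Theorem C. Define $\partial:\bar E\to\bar E$ by $\partial(a)=\bar za-a\bar z$. If $y$ differs from $\bar z$ by a central element, then $\partial(a)=[y,a]$. Since $k$ has characteristic $p$, it follows that
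$$\partial^{p-1}(a)=\sum_{i=0}^{p-1}y^iay^{p-1-i}.\tag{3}$$

**Lemma 2.1.** (i) *The kernel of $\mathrm{Tr}$ is $[z,E]$. An element of $E$ which commutes with $z$ modulo $p^n$ lies in $E^z+p^nE$.*

(ii) *We have $\partial^p=0$ and*
$$\ker\partial^{p-1}=\ker\partial+\mathrm{im}\,\partial,\qquad \ker\partial\cap\mathrm{im}\,\partial=\mathrm{im}\,\partial^{p-1},\qquad E(z)=\ker\partial/\mathrm{im}\,\partial^{p-1}.$$

*Proof.* Let $\sigma$ be conjugation by $z$. By (a), $E$ is a direct sum of trivial and regular lattices for a group of order $p$ acting through $\sigma$. The map $[z,-]$ is the product of $\sigma-1$ with right multiplication by $z$, which is invertible and commutes with $\sigma$. So the statements reduce to the corresponding ones for $\sigma-1$ on these two lattices, where they are clear. $\square$

Decompose $1$ into primitive orthogonal idempotents of $E^z$. Let $j''$ be the sum of those lying in $\mathrm{Tr}(E)$, and put $X''=j''X$ and $X'=(1-j'')X$. By Puig's form of Green's indecomposability theorem [19, §23], $X''$ is a direct sum of $p$ submodules which $z$ permutes cyclically. So $z$ has trace zero on every $X''\otimes_AS_\chi$.

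Replacing $X$ by $X'$ therefore preserves (a), (b), (c) and $E(z)$, and we do so from now on. Then $\mathrm{Tr}(E)\subseteq J(E^z)$, so *every element of $\mathrm{im}\,\partial^{p-1}$ is nilpotent*. By (c) we have $E\ne0$, and hence $E(z)\neq0$.

By (b) there is $c\in Z(A)$ with $z-c\in\mathrm{Tr}(E)$. Put $x=\bar z-\bar c$. The element $\gamma-c^p$ vanishes in $E(z)$, so it lies in $J(Z(A))$. Thus $x^p=\bar\gamma-\bar c^p$ is central and nilpotent.

**Proposition 2.2.** *There is a decomposition of $\bar A$-modules $\bar X=\bigoplus_{i\in\mathbb Z/p}X_i$, with $xX_i\subseteq X_{i+1}$, such that*

(i) *$x:X_i\to X_{i+1}$ is an isomorphism for $1\le i\le p-2$;*

(ii) *the induced grading of $E(z)$ is concentrated in degree $0$.*

*Proof.* Choose $a\in E$ with $\sum_iz^iaz^{p-1-i}=z-c$, and put $\beta=-\partial^{p-2}(\bar a)$. Then $[\beta,x]=x$. Hence $x$ maps the generalised $\lambda$-eigenspace of $\beta$ on $\bar X$ into the generalised $(\lambda+1)$-eigenspace. Choose an $\mathbb F_p$-linear map $\pi:k\to\mathbb F_p$ with $\pi(1)=1$. Let $X_i$ be the sum of the generalised eigenspaces with $\pi(\lambda)=i$.

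Let $\varphi\in E^z$. Then $\sum_iz^i[a,\varphi]z^{p-1-i}=[z-c,\varphi]=0$, so $[a,\varphi]\in[z,E]$ by 2.1(i). Therefore
$$[\beta,\bar\varphi]=-\partial^{p-2}[\bar a,\bar\varphi]\in\mathrm{im}\,\partial^{p-1}.$$
So $[\beta,-]$ acts as zero on $E(z)$. The grading of $\bar E$ is obtained by applying $\pi$ to the eigenvalues of $[\beta,-]$, and (ii) follows.

In (i) we may assume that $p$ is odd. We first show that $x^{p-1}\in J(\bar E)$. Since $\bar E/J(\bar E)$ is semisimple, there is $y$ with $x^{p-1}yx^{p-1}\equiv x^{p-1}$ modulo $J(\bar E)$. As $x^p\in J(\bar E)$, formula (3) gives $\partial^{p-1}(y)x^{p-1}\equiv x^{p-1}$. But $\partial^{p-1}(y)$ is nilpotent, so $x^{p-1}\equiv0$.

Put $V=\bar X/\bar XJ(\bar A)$. On $V$ we now have
$$x^{p-1}=0,\qquad x=\sum_{i=0}^{p-1}x^i\bar ax^{p-1-i}.\tag{4}$$
The grading by generalised eigenspaces of $\beta$ allows us to write $V$ as a direct sum of graded Jordan blocks of $x$.

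Consider a block of size $m$ with $2\le m\le p-2$. Restrict the second equation in (4) to this block, project back onto it, and multiply on the left by $x^{m-2}$. A nonzero term on the right would need both $i\le1$ and $i\ge p-m\ge2$. So $x^{m-1}$ vanishes on the block, which is absurd. Hence all blocks have size $1$ or $p-1$.

We determine their degrees from the formula
$$\beta=-\sum_{i=0}^{p-2}(-1)^i\binom{p-2}{i}x^{p-2-i}\bar ax^i .$$
It shows that $\beta(\ker x)\subseteq\mathrm{im}\,x$ on $V$. So $\beta$ is zero on $\ker x/(\ker x\cap\mathrm{im}\,x)$, and the blocks of size $1$ lie in degree $0$.

The formula also gives $x^{p-2}\beta=x^{p-2}\bar ax^{p-2}$ on $V$. Multiplying the second equation in (4) by $x^{p-3}$ gives $x^{p-2}\bar ax^{p-2}=x^{p-2}$. So $\beta$ is the identity on $V/\ker x^{p-2}$, and the blocks of size $p-1$ occupy the degrees $1,\dots,p-1$.

Thus the maps in (i) induce isomorphisms modulo the radical. The $X_i$ are projective, so these maps are isomorphisms. $\square$

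Choose projective $A$-modules $T^0$ and $T^1$ lifting $X_0$ and $X_1$. Put $T=T^0\oplus T^1$, and write $\mathcal E=\mathrm{End}_A(T)=\mathcal E^0\oplus\mathcal E^1$ as the sum of its even and odd parts.

By 2.2(i) we can identify $X$ with $T^0\oplus(T^1)^{p-1}$ in such a way that $x$ is given by (1) modulo $p$, for some $\bar d\in\bar{\mathcal E}^1$. Then $\bar d^{\,2}=\bar\gamma-\bar c^p$ is central.

For arbitrary $u\in Z(A)$ and $d\in\mathcal E^1$, define $\xi\in E$ by (1) and put $t(u,d)=u+\xi$. For $\varphi\in\mathcal E^0$, let $\varphi^\sharp\in E$ act as $\varphi$ on each of the $p$ summands. For $y\in\mathcal E^1$, let $y^\flat\in E$ send $m\in T^0$ to $(ym)_1$, send $m_{p-1}$ to $ym$, and kill the other $m_i$. Finally put $D\varphi=d\varphi-\varphi d$ and $Dy=dy+yd$. Then
$$t(u,d+y)=t(u,d)+y^\flat,\qquad[t(u,d),\varphi^\sharp]=(D\varphi)^\flat,\qquad t(u,d)^p=u^p+(d^2)^\sharp .\tag{5}$$

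The first two identities are immediate. For the third, let $g(\xi)$ be the polynomial $((\xi+u)^p-u^p)/\xi$. The relations (1) say that $g(\xi)m_1=dm$ for $m\in T^1$. So $\xi g(\xi)$ and $(d^2)^\sharp$ agree on $T^0$ and on the first copy of $T^1$. Both commute with $\xi$, so they are equal.

The binomial coefficients in (1) are divisible by $p$. Hence, for $v\in Z(A)$ and $n\ge1$,
$$t(u+p^nv,d)\equiv t(u,d)+p^nv\pmod{p^{n+1}}.\tag{6}$$

Since $\bar d^{\,2}$ is central, $(\bar{\mathcal E},D)$ is a $\mathbb Z/2$-graded complex.

**Proposition 2.3.** *We have $H^1(\bar{\mathcal E})=0$, and $\varphi\mapsto\varphi^\sharp$ induces an algebra isomorphism $H^0(\bar{\mathcal E})\cong E(z)$.*

*Proof.* We use the grading of $\bar E$ from 2.2, for which $\partial$ has degree $1$. Call the components $X_i\to X_{i+1}$ with $1\le i\le p-2$ of an element of degree $1$ its *inner* components. The inner components of $x$ are identity maps, which has two consequences.

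- If $\psi$ has degree $0$, the inner components of $\partial\psi$ vanish exactly when $\psi=\varphi^\sharp$ for some $\varphi\in\bar{\mathcal E}^0$.
- Every element of degree $1$ has the form $y^\flat+\partial\psi$ with $\psi$ of degree $0$.

Taking the part of $(x+y^\flat)^p=((\bar d+y)^2)^\sharp$ which is linear in $y$, and using (3), we also get
$$\partial^{p-1}(y^\flat)=(Dy)^\sharp.$$
So the degree $0$ part of $\ker\partial$ consists of the $\varphi^\sharp$ with $D\varphi=0$. The degree $0$ part of $\mathrm{im}\,\partial^{p-1}$ consists of the $(Dy)^\sharp$. By 2.2(ii) this proves the statement about $H^0$.

Now let $y$ be odd with $Dy=0$. Then $y^\flat$ lies in $\ker\partial^{p-1}=\ker\partial+\mathrm{im}\,\partial$. By 2.2(ii), the degree $1$ part of $\ker\partial$ lies in $\mathrm{im}\,\partial$. So $y^\flat=\partial\psi$ with $\psi$ of degree $0$. The inner components of $y^\flat$ vanish, so $\psi=\varphi^\sharp$, and $y=D\varphi$ by (5). $\square$

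We can now lift the relations to $\mathcal O$.

**Proposition 2.4.** *There are $u\in Z(A)$ lifting $\bar c$, and $d\in\mathcal E^1$ lifting $\bar d$, such that $z$ is conjugate to $t(u,d)$ by an element of $1+pE$. Moreover $d^2=\gamma-u^p$ on $T$.*

*Proof.* Suppose that $z\equiv t(u,d)$ modulo $p^n$, as is the case for $n=1$. We show that this becomes a congruence modulo $p^{n+1}$ after changing $u$ and $d$ by multiples of $p^n$ and conjugating $z$ by an element of $1+p^nE$. Such a conjugation preserves (a) and does not change $\bar z$. The first assertion then follows by completeness, and the second from (5).

Write $t=t(u,d)$ and $z=t+p^ny$. Taking $p$-th powers and using (3) and (5), we find that
$$d^2+u^p-\gamma=p^n\eta\quad\text{with }\eta\in\mathcal E^0,\qquad \bar\eta^\sharp=-\partial^{p-1}(\bar y).$$
The element $\eta$ commutes with $d$. By 2.3 we have $\bar\eta=D\bar w$ for some $w\in\mathcal E^1$. Replacing $d$ by $d-p^nw$, we may assume that $\bar\eta=0$.

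Then $d^2$ is central modulo $p^{n+1}$, and $\partial^{p-1}(\bar y)=0$. Conjugating $z$ by $1+p^n\psi$ changes $\bar y$ by $-\partial\bar\psi$. By 2.1(ii) we may therefore assume that $\bar y\in\ker\partial$.

We claim that the image of $\bar y$ in $E(z)$ is central. By 2.3, any element of $E(z)$ is represented by $\bar\varphi^\sharp$ for some even cycle $\bar\varphi$. Since $\mathcal E/p^{n+1}\mathcal E$ is a complex and $H^1(\bar{\mathcal E})=0$, we can lift $\bar\varphi$ step by step to $\varphi\in\mathcal E^0$ with $D\varphi\equiv0$ modulo $p^{n+1}$. By (5),
$$[z,\varphi^\sharp]\equiv p^n[y,\varphi^\sharp]\pmod{p^{n+1}}.$$
In particular $\varphi^\sharp$ commutes with $z$ modulo $p^n$. By 2.1(i) we have $\varphi^\sharp\in E^z+p^n\psi'$ for some $\psi'\in E$, and hence $[\bar y,\bar\varphi^\sharp]=\partial\bar\psi'$. This element lies in $\ker\partial\cap\mathrm{im}\,\partial=\mathrm{im}\,\partial^{p-1}$, which proves the claim.

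By (b) there is $v\in Z(A)$ with $\bar y-\bar v\in\mathrm{im}\,\partial^{p-1}\subseteq\mathrm{im}\,\partial$. After one more conjugation we have $\bar y=\bar v$. Then $z\equiv t(u+p^nv,d)$ modulo $p^{n+1}$ by (6). $\square$

We change the identification of $X$ with $T^0\oplus(T^1)^{p-1}$ so that $z=t(u,d)$. The characters now determine $u^p$.

**Corollary 2.5.** *We have $u^p=\gamma$ and $d^2=0$.*

*Proof.* Fix $\chi$, and let $n_i$ be the dimension of $T^i\otimes_AS_\chi$. By (1), the trace of $\xi$ on $X\otimes_AS_\chi$ is $-p\,\omega_\chi(u)n_1$. So the trace of $z$ is
$$\omega_\chi(u)\bigl(n_0+(p-1)n_1\bigr)-p\,\omega_\chi(u)n_1=\omega_\chi(u)(n_0-n_1).\tag{7}$$
Hence $n_0\ne n_1$ by (c), and the odd map $d$ is not invertible on $T\otimes_AS_\chi$. Its square is the scalar $\omega_\chi(\gamma-u^p)$, which must therefore vanish. This holds for every $\chi$, and $K\otimes_{\mathcal O}A$ is semisimple. $\square$

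## 3 The tilting complex

We keep the notation of Section 2. By 2.5, $(T,d)$ is a $\mathbb Z/2$-graded complex. Put $\Lambda=H^0(\mathcal E)$.

**Lemma 3.1.** *We have $H^1(\mathcal E)=0$. The algebra $\Lambda$ is $\mathcal O$-free with $\bar\Lambda\cong E(z)$, and every $\mathcal O$-linear derivation of $\Lambda$ is inner.*

*Proof.* All statements but the last follow from 2.3, Nakayama's lemma and the long exact sequence for multiplication by $p$ on $\mathcal E$.

The algebra $K\otimes_{\mathcal O}\Lambda$ is the product of the endomorphism algebras of the spaces $H^i(T\otimes_AS_\chi)$, so it is semisimple. Hence $HH^1(\Lambda)$ is a torsion $\mathcal O$-module. The surjection in (b) factors through $Z(\Lambda)$, so the first map in the exact sequence
$$Z(\Lambda)\longrightarrow Z(\bar\Lambda)\longrightarrow HH^1(\Lambda)\xrightarrow{\ p\ }HH^1(\Lambda)$$
is surjective. Thus $HH^1(\Lambda)$ is also torsion free, and it vanishes. $\square$

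The next proof uses the familiar fact that a rigid object has an open orbit.

**Lemma 3.2.** *There is a bounded complex $C$ of projective $A$-modules from which $(T,d)$ is obtained by reading the degrees modulo $2$.*

*Proof.* The unit group of $\bar{\mathcal E}^0$ acts by conjugation on the scheme of those $y\in\bar{\mathcal E}^1$ with $y^2=0$. The tangent space at $\bar d$ is the kernel of $D$ on $\bar{\mathcal E}^1$. The stabiliser of $\bar d$ is open in the kernel of $D$ on $\bar{\mathcal E}^0$, so the orbit has the dimension of $D(\bar{\mathcal E}^0)$. These two dimensions agree by 2.3. So the orbit is open, and it contains $\lambda\bar d$ for all but finitely many $\lambda\in k$.

Choose such a $\lambda\neq0$ of multiplicative order greater than $\dim_k\bar T$, and an even unit $g$ with $g\bar d=\lambda\bar dg$. Then $\bar d$ maps the generalised $\nu$-eigenspace of $g$ into the generalised $\lambda\nu$-eigenspace. The eigenvalues of $g$ fall into finite strings $\nu,\lambda\nu,\lambda^2\nu,\dots$, none of which closes up.

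Let $m(\nu)$ be the position of $\nu$ in its string. Put the part of $\bar T^i$ belonging to $\nu$ in degree $m(\nu)$ or $m(\nu)+1$, whichever is congruent to $i$ modulo $2$. This is a $\mathbb Z$-grading for which $\bar d$ has degree $1$. Lift it to a grading of $T$ by projective submodules, compatible with parity.

Suppose that $d=d'+p^ny$, where $n\geq1$, the map $d'$ has degree $1$, and $y$ has no component of degree $1$. The components of degree different from $2$ in the equation $d^2=0$ give $D\bar y=0$. By 2.3 we have $\bar y=D\bar\varphi$ for some $\varphi\in\mathcal E^0$. Conjugating $d$ by $1+p^n\varphi$ makes it homogeneous modulo $p^{n+1}$. Passing to the limit proves the lemma. $\square$

*Proof of Theorem C.* Statements (i) and (iii) follow from 2.4, 2.5 and 3.2. By 3.1 the complex $C$ has no self-extensions of odd degree, and
$$\Lambda=\bigoplus_{m\text{ even}}\Lambda_m,\qquad\Lambda_m=\mathrm{Hom}_{K^b(A)}(C,C[m]).$$
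Shifting a direct summand of $C$ by an even integer does not change $T$. It remains to show that such shifts can make this grading trivial.

Write $C$ as the direct sum of a contractible complex and of indecomposable non-contractible complexes $C_s$, with corresponding idempotents $f_s\in\Lambda_0$. Form a graph on the indices $s$, with an arrow of weight $m$ from $r$ to $s$ whenever $f_s\Lambda_mf_r\ne0$. The weight of a closed walk is the sum of the weights of its arrows, those traversed backwards being counted negatively. Shifts do not change these weights. Let $N\ge0$ generate the subgroup of $\mathbb Z$ which they span.

Shift the $C_s$ so that the arrows of a spanning forest have weight $0$. Then the weight of every arrow is a multiple of $N$, and we have finished if $N=0$.

Suppose that $N\neq0$. Multiplication by $m/N$ on $\Lambda_m$ is a derivation of $\Lambda$. By 3.1 it equals $[v,-]$ for some $v$, which we may take in $\Lambda_0$. The element $v$ commutes with each $f_s$. Let $\nu_s\in k$ be the residue of $vf_s$ in the local ring $f_s\Lambda_0f_s$.

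The only eigenvalue of $[v,-]$ on $f_s\bar\Lambda_mf_r$ is $\nu_s-\nu_r$. So $m/N=\nu_s-\nu_r$ in $k$ for every arrow of weight $m$ from $r$ to $s$. The weight of every closed walk is therefore divisible by $pN$, contrary to the choice of $N$. $\square$

We return to the block $B$ and apply Theorem C as in 1.3. We still have to show that $C$ generates the derived category.

Let $\langle h\rangle$ be a group of order $p$. For $A'=\bar B$ or $kLe$, let $\mathcal S(A')$ be the thick subcategory of the stable module category of $A'\otimes_kk\langle h\rangle$ formed by the modules which are projective over $A'$. We regard $A'$ as an object on which $h$ acts trivially. The graded morphism spaces are given by Tate cohomology:
$$\mathrm{Hom}^*(U,U')=\hat H^*(\langle h\rangle,\mathrm{Hom}_{A'}(U,U')).$$
Since $A'$ is symmetric, the $k\langle h\rangle$-modules $\mathrm{Hom}_{A'}(U,U')$ and $\mathrm{Hom}_{A'}(U',U)$ are dual to each other. Hence
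$$\mathrm{Hom}^*(U,U')=0\iff\mathrm{Hom}^*(U',U)=0.\tag{8}$$

**Lemma 3.3.** *Every object $U$ of $\mathcal S(kLe)$ is a direct sum $U_1\oplus U_2$, where $U_1$ lies in the thick subcategory generated by $kLe$, and $U_2$ is projective over $k\langle h\rangle$.*

*Proof.* We use support varieties for $\Gamma=L\times\langle h\rangle$; see [2, Chapter 5]. The variety of $\Gamma$ is the product of the variety of $L$ with a line $\ell$, the variety of $\langle h\rangle$. As $U$ is projective over $kL$, its variety meets the hypersurface belonging to $L$ only in the origin. So it has dimension at most one.

By Carlson's theorem [5], a module whose variety is the union of two closed homogeneous subvarieties meeting only in the origin decomposes accordingly. Thus $U=U_1\oplus U_2$, where the variety of $U_1$ lies in $\ell$ and that of $U_2$ meets $\ell$ only in the origin. In particular $U_2$ is projective over $k\langle h\rangle$.

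The module $kL=\mathrm{Ind}_{\langle h\rangle}^\Gamma(k)$ has variety $\ell$. By the classification of thick tensor ideals [3, Theorem 3.4], the one generated by $kL$ contains every module whose variety lies in $\ell$, and so it contains $U_1$. For any $k\Gamma$-module $U'$, the module $kL\otimes_kU'\cong\mathrm{Ind}_{\langle h\rangle}^\Gamma\mathrm{Res}(U')$ is filtered by copies of $kL$. This ideal is therefore just the thick subcategory generated by $kL$. Multiplying by $e$ finishes the proof. $\square$

**Proposition 3.4.** *The complex $\bar C$ generates the derived category of all $\bar B$-modules as a localising subcategory.*

*Proof.* Put $M=e\bar B$, a $kLe$-$\bar B$-bimodule which is projective on both sides. The map $x=\bar z-\bar u$ is a bimodule endomorphism of $M$ with $x^p=0$. Letting $h$ act as $1+x$, we obtain adjoint triangle functors
$$\Phi=-\otimes_{kLe}M:\mathcal S(kLe)\to\mathcal S(\bar B),\qquad\Psi=\mathrm{Hom}_{\bar B}(M,-):\mathcal S(\bar B)\to\mathcal S(kLe).$$
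Here $h$ acts diagonally on tensor products and by conjugation on homomorphisms. Note that $\mathrm{Hom}^*(M,U)=\hat H^*(\langle h\rangle,\Psi U)$.

For $U$ in $\mathcal S(\bar B)$, let $\mathcal C(U)$ be the periodic complex of $\bar B$-modules
$$\cdots\longrightarrow U\xrightarrow{\,h-1\,}U\xrightarrow{(h-1)^{p-1}}U\xrightarrow{\,h-1\,}U\longrightarrow\cdots.$$
It computes $\hat H^*(\langle h\rangle,U)$. This construction is exact in $U$ and takes projective modules to acyclic complexes.

In the decomposition $M=\bar X'\oplus\bar X''$ of Theorem C, the identity of $\bar X''$ is a trace, so $\mathcal C(\bar X'')$ is acyclic. The grading of 2.2 splits $\mathcal C(\bar X')$ into $p$ complexes
$$\cdots\to X_i\to X_{i+1}\to X_i\to\cdots.$$
Those with $1\le i\le p-2$ are acyclic. The other two are $\bigoplus_n\bar C[2n]$ and $\bigoplus_n\bar C[2n+1]$. Hence, in the derived category,
$$\mathcal C(M)\cong\bigoplus_{n\in\mathbb Z}\bar C[n].\tag{9}$$

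We claim that $\bar B$ lies in the thick subcategory of $\mathcal S(\bar B)$ generated by $M$. The unit of adjunction $U\to\Psi\Phi U$ induces an isomorphism on $\hat H^*(\langle h\rangle,-)$ for $U=kLe$. Indeed, it is then the map $kLe\to\mathrm{End}_{\bar B}(M)$, and by 1.3 and 2.1 its target is the direct sum of its image and a free $k\langle h\rangle$-module. The same therefore holds for all $U$ in the thick subcategory generated by $kLe$.

Decompose $\Psi\bar B=U_1\oplus U_2$ as in 3.3. Then $W=\Phi U_1$ lies in the thick subcategory generated by $M$. Complete the map $W\to\bar B$ adjoint to the inclusion of $U_1$ to a triangle
$$W\longrightarrow\bar B\longrightarrow W'\longrightarrow W[1].$$
The composite $U_1\to\Psi W\to\Psi\bar B$ is the inclusion. Both this composite and its first factor induce isomorphisms on Tate cohomology. Hence $\mathrm{Hom}^*(M,W')=0$.

It follows that $\mathrm{Hom}^*(W,W')=0$, and by (8) also $\mathrm{Hom}^*(W',W)=0$. So $\bar B\cong W\oplus W'$, with no morphisms between the two summands. The endomorphism algebra of $\bar B$ in $\mathcal S(\bar B)$ is the block algebra $\bar B$, so one of the summands is zero.

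If $W=0$, then $\mathrm{Hom}^*(M,\bar B)=0$, and (8) gives $\hat H^*(\langle h\rangle,M)=0$. This contradicts (9), since $\bar C$ is not acyclic. So $\bar B\cong W$, as claimed.

The objects $U$ for which $\mathcal C(U)$ lies in the localising subcategory generated by $\bar C$ form a thick subcategory. It contains $M$ by (9), and hence it contains $\bar B$. As $\mathcal C(\bar B)=\bigoplus_n\bar B[n]$, the proposition follows. $\square$

*Proof of Theorem B.* Statement (i) follows from 1.3 and Theorem C(i). By Theorem C(ii), the complex $\bar C$ has no self-extensions in nonzero degrees, and its endomorphism algebra is $kLe$. By 3.4 it is a compact generator, so its summands generate the perfect complexes [15]. Thus $\bar C$ is a tilting complex. A tilting complex over $\bar B$ has a unique lift to $B$, and the lift is a tilting complex [17]. So $C$ is a tilting complex. $\square$

*Proof of Theorem A and the Corollary.* Choose subgroups $1=R_0<R_1<\dots<R_n=R$, each of index $p$ in the next. Put $G_i=C_G(R_i)$ and take $z_i\in R_{i+1}\setminus R_i$.

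The block $e_{R_i}$ of $G_i$ has fusion system $\mathcal F$. Moreover $z_i^p\in Z(G_i)$ and $C_{G_i}(z_i)=G_{i+1}$. By Theorem B and Rickard's theorem [16], the algebras $kG_ie_{R_i}$ and $kG_{i+1}e_{R_{i+1}}$ are derived equivalent. This proves Theorem A.

A derived equivalence preserves the number of simple modules and the centre, and the dimension of the centre of a block is its number of ordinary irreducible characters. The surjections of 1.1 along the chain are therefore isomorphisms.

A derived equivalence also preserves the Cartan matrix up to congruence over $\mathbb Z$. Since $R$ is central in $C_G(R)$, the Cartan matrix of $e_R$ is $|R|$ times that of the corresponding block of $C_G(R)/R$. Taking $R=Z(\mathcal F)$ gives the last assertion. $\square$

**Remark 3.5.** Theorem B shows that $\mathcal OGb$ is derived equivalent to some $\mathcal O$-free lift $\Lambda$ of $kLe$. We have not shown that $\Lambda\cong\mathcal OL\hat e$, nor that the equivalence in Theorem A can be chosen splendid. Our argument also does not give a new proof of the group theoretic $Z^*$-theorem, for which one needs an isomorphism of principal blocks. It is natural to ask whether the relations (1) can be chosen compatibly with the Brauer construction at all subgroups of $P$, and whether this would lead to a splendid equivalence.
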